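\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Jd}{Jd}
\DeclareMathOperator{\Mg}{Mg}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\GL}{GL}
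\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\title{Proper affine actions: a necessary and sufficient criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected nonabelian reductive real group acting on a vector space $V$. We determine exactly when $G\ltimes V$ has a subgroup with Zariski-dense linear part that acts properly discontinuously on $V$. For semisimple $G$, this happens if and only if the longest element of the restricted Weyl group moves some vector fixed by the centralizer of a maximal split torus. This proves a conjecture of Smilga, who had shown that the condition is sufficient. For reductive $G$, exactly one further family of representations appears. We also show that for non-reductive groups the answer cannot be read off the action of a Levi factor.
\end{abstract}

\tableofcontents

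\section{Introduction}

\subsection{Background and motivation}

Let a group $\Gamma$ act by affine maps on a finite-dimensional real vector space $V$. We call the action \emph{proper} (short for properly discontinuous) if, for each bounded set $B$, only finitely many $\gamma\in\Gamma$ satisfy $\gamma B\cap B\neq\emptyset$. Milnor \cite{Mil77} asked whether such a group must be virtually solvable. For cocompact actions this is Auslander's conjecture, which is known up to dimension six \cite{AMS20}. In general the answer is no: Margulis \cite{Mar83} found proper actions of nonabelian free groups on $\R^3$. The survey \cite{DDGS20} tells the history.

It is natural to sort proper actions by the Zariski closure of their linear part. Given a group $G$ and a representation on $V$, does $G\ltimes V$ have a subgroup that acts properly and whose linear part is Zariski-dense in $G$? The following was known; the notation is recalled in the next subsection.
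\begin{itemize}
\item Abels, Margulis and Soifer \cite{AMS02,AMS11} settled the standard representation of $\SO^+(p,q)$.
\item Smilga \cite{Smi16} proved that, for semisimple $G$, the answer is yes as soon as $w_0$ acts nontrivially on $V^L$. He conjectured that this condition is also necessary.
\item In \cite{Smi18} he proved necessity for irreducible representations under two more assumptions. The first is $V^0=V^L$, which often fails when $G$ is not split. The second is that the representation is \emph{non-swinging}: $w_0$ fixes no nonzero restricted weight.
\item Smilga's condition has been translated into highest weights for split groups \cite{LFS18}, and studied for orthogonal and exceptional groups in \cite{Smi22}.
\end{itemize}
We prove Smilga's conjecture in full, and we answer the question for all reductive groups.

\subsection{Basic notations}

Throughout Sections 1--6, $G$ is the identity component of the group of real points of a connected reductive algebraic group. We fix an algebraic representation $\rho$ of $G$ on $V$, which need not be faithful or irreducible. The image of any representation of a connected semisimple Lie group is of this form. We write:
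\begin{itemize}
\item $S$ for the derived group of $G$, and $T$ for the identity component of its center.
\item $K$ for a maximal compact subgroup, and $\fa=\fa_S\oplus\ft$ for a compatible Cartan subspace, with $\fa_S$ tangent to $S$ and $\ft$ tangent to $T$. We have $T=T_c\times\exp\ft$ with $T_c$ compact, and $G=(ST_c)\times\exp\ft$. So each $\chi\in\ft^*$ defines a homomorphism $G\to\R$, also written $\chi$.
\item $L=M\exp\fa$ for the centralizer of $\fa$, where $M=L\cap K$.
\item $\fa^{++}$ for an open Weyl chamber, $N^\pm$ for the associated opposite maximal unipotent subgroups, and $P^+=LN^+$.
\item $w_0$ for the longest element of the restricted Weyl group, and $\tilde w_0\in K\cap S$ for a representative.
\item $V^\lambda$ for the restricted weight space of $\lambda\in\fa^*$, and $V^L\subset V^0$ and $V^G$ for the spaces of vectors fixed by $L$ and by $G$.
\end{itemize}
The element $w_0$ acts on $V^L$ as an involution. Finally, the space
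\[V^-:=\{v\in V \mid v\text{ is fixed by $M$ and by $\exp\fa_S$, and }\tilde w_0v=-v\}\]
is stable under $\ft$. Let $\Omega^-\subset\ft^*$ be the set of weights of $\ft$ in $V^-$. Then $0\in\Omega^-$ if and only if $w_0$ acts nontrivially on $V^L$.

\subsection{Statement of main result}

\begin{mainthm}
Assume that $G$ is not abelian. The following are equivalent.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Some nonabelian free subgroup of $G\ltimes V$ has Zariski-dense linear part and acts properly on $V$.
\item Some subgroup of $G\ltimes V$ has Zariski-dense linear part and acts properly on $V$.
\item At least one of the following holds:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $w_0$ acts nontrivially on $V^L$;
\item $V^G\neq0$, and there are $\chi_1,\chi_2\in\Omega^-$ and $Y\in\ft$ with $\chi_1(Y)>0>\chi_2(Y)$.
\end{enumerate}
\end{enumerate}
\end{mainthm}

Condition (ii) requires both a noncompact center and a nonzero invariant vector. Hence:

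\begin{corollary}[Smilga's conjecture]
Let $G$ be nonabelian, and suppose that $G$ is semisimple or that $\rho$ is irreducible. Then $G\ltimes V$ has a subgroup with Zariski-dense linear part acting properly on $V$ if and only if $w_0$ acts nontrivially on $V^L$.
\end{corollary}

\begin{example}~
\begin{enumerate}
\item If $G$ is semisimple and $V^L=0$, there is no such subgroup. This contains the result of \cite{AMS11} on $\SO^+(p,q)$ with $|p-q|\ge2$.
\item Let $\SL_3(\R)$ act on $S^{3k}\R^3$, with $k\geq1$. The line $V^L$ is spanned by $(e_1e_2e_3)^k$, and $w_0$ acts on it by $(-1)^k$. So such a subgroup exists exactly when $k$ is odd. These representations are swinging, so \cite{Smi18} does not cover the even case.
\item Let $(g,t)\in\SO^+(2,1)\times\R_{>0}$ act on $\R^{2,1}\oplus\R^{2,1}\oplus\R$ by $(x,y,c)\mapsto(tgx,t^{-1}gy,c)$. Then (ii) holds and (i) fails. So Smilga's condition is not necessary for reductive groups in general.
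\end{enumerate}
\end{example}

We do not classify the non-reductive linear parts. We do show that the obvious extension of the criterion to them is false.

\begin{theorem}\label{thm:nonred}
A free group of rank two acts properly on $\R^7$ by affine maps, with linear part Zariski-dense in a group $\SL_3(\R)\ltimes\R^6$ whose Levi factor acts as $\R^3\oplus(\R^3)^*\oplus\R$. This representation of $\SL_3(\R)$ does not satisfy \textnormal{(c)}.
\end{theorem}

\subsection{Strategy of the proof}

The main task is to prove that (b) implies (c). Suppose for simplicity that $G$ is semisimple and that $w_0$ is trivial on $V^L$. Inversion then reverses the Margulis invariant. As in Margulis's opposite sign lemma and in \cite{AMS02,Smi18}, we look for long words whose translation parts cancel. There are two obstacles, one for each extra assumption of \cite{Smi18}.
\begin{itemize}
\item In a swinging representation, $g$ and $g^{-1}$ may expand different weight spaces, so their product is of no direct use. We study the cone generated by the \emph{pairs} (Jordan projection, Margulis invariant). We show that it is convex, and that no linear relation ties the two entries together. This gives elements that all expand the same weight spaces and whose Margulis invariants point in all directions.
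\item When $V^0\neq V^L$, the Margulis invariant records only part of the translation along $V^0$. We multiply rotated copies of a word so that the other part shrinks by a definite factor, correct the Margulis invariant, and iterate.
\end{itemize}

The first step follows Benoist's work on limit cones \cite{Ben97}. For cones of Margulis invariants, results on convexity and nonempty interior are due to Sambarino \cite{Sam24} and Ghosh \cite{Gho23}. Such results, and a properness criterion, have also been announced by Kassel and Smilga (see the accounts in \cite{Sam24,BCS26}). For the adjoint representation, Theorem~B of \cite{Sam24} is a joint statement on the two invariants. We need a joint statement in every representation, and we prove it directly. Rotations were used to cancel translations in \cite{AMS11}.

To construct proper actions, we follow neutral linear forms along a word, in the spirit of Goldman, Labourie and Margulis \cite{GLM09}. This handles case (ii), and also gives a short proof of the theorem of \cite{Smi16}.

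\subsection{Plan of the paper}

Section~\ref{sec:prelim} introduces the invariants and the coordinates in which we multiply affine maps. Section~\ref{sec:cone} studies the cone of invariants. Section~\ref{sec:nonproper} proves a criterion for non-properness, and Section~\ref{sec:construction} constructs proper actions. The Main Theorem is deduced in Section~\ref{sec:proof}, and Theorem~\ref{thm:nonred} is proved in Section~\ref{sec:nonred}.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}--\ref{sec:nonproper} we assume that $S$ is not compact. We set $H:=G\ltimes V$, with Lie algebra $\fh$. We write $\ell(h)$ for the linear part of $h$ and $\tau_v$ for the translation by $v$, so that $h=\tau_{h(0)}\ell(h)$. The case $V=0$ is allowed.

\subsection{Invariants of loxodromic maps}

Fix a $K$-invariant Euclidean structure on $V$ for which the restricted weight spaces are orthogonal. The orthogonal projection $\pi\colon V\to V^L$ commutes with $\tilde w_0$, and $\pi(lv)=\pi(v)$ for $l\in L$. So we get a homomorphism
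\[\theta\colon L\ltimes V\to\fa\times V^L,\qquad \theta(\tau_vl):=(X,\pi(v))\quad\text{for }l\in M\exp X.\]

An element $h\in H$ is \emph{loxodromic} if it has a conjugate $h'$ with $\ell(h')\in M\exp\fa^{++}$. We then set
\[\Theta(h)=(\Jd(h),\Mg(h)):=\theta(h').\]
The two entries are the \emph{Jordan projection} and the \emph{Margulis invariant} of $h$. They do not depend on $h'$, because of the following fact, seen by comparing hyperbolic parts:
\begin{equation}\label{eq:conj}
\text{if $\varphi\in G$ conjugates an element of $M\exp\fa^{++}$ to another one, then $\varphi\in L$.}
\end{equation}
For $n\geq1$ we have $\Theta(h^n)=n\Theta(h)$. Conjugating by $\tilde w_0$ gives $\Theta(h^{-1})=-w_0\Theta(h)$.

\begin{definition}
A vector of $\fa^{++}$ is \emph{generic} if no nonzero restricted weight of $\rho$ vanishes on it. The connected components of the set of generic vectors are the \emph{sectors}. An element of $H$ is \emph{generic} if it is loxodromic and its Jordan projection is generic.
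\end{definition}

Set $Z:=L\ltimes V^0$. If $l\in M\exp X$ with $X$ generic, then $l-\Id$ is invertible on $\bigoplus_{\lambda\neq0}V^\lambda$. Hence every generic $h$ is conjugate to some $z\in Z$ with $\theta(z)=\Theta(h)$.

\subsection{Coordinates on the big cell}

Fix a sector $\cC$. Let $V^>$ and $V^<$ be the sums of the $V^\lambda$ with $\lambda$ respectively positive and negative on $\cC$. The groups
\[U^+:=N^+\ltimes V^>,\qquad U^-:=N^-\ltimes V^<\]
are unipotent and normalized by $Z$. Their Lie algebras satisfy $\fh=\fu^-\oplus\mathfrak z\oplus\fu^+$. The set $\cB:=\ell^{-1}(N^-LN^+)$ is Zariski-open and does not depend on $\cC$. Each $h\in\cB$ can be written uniquely as
\[h=u^-(h)\,z(h)\,u^+(h)\in U^-ZU^+,\]
and the three factors are regular functions on $\cB$. To see this, write $h=n^-\tau_wln^+$ and split $w$ along $V^<\oplus V^0\oplus V^>$.

Let $h,h'\in\cB$, with $z=z(h)$ and $z'=z(h')$. Suppose that $u^+(h)u^-(h')=v^-cv^+\in U^-ZU^+$. Then $hh'\in\cB$, and
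\begin{equation}\label{eq:product}
u^-(hh')=u^-(h)\cdot zv^-z^{-1},\qquad z(hh')=zcz',\qquad u^+(hh')=z'^{-1}v^+z'\cdot u^+(h').
\end{equation}

Fix a norm on $\fh$, and put $|u|:=\|\log u\|$ for $u\in U^\pm$. For $z\in Z$ set
\[s(z):=\max\big(\|\Ad(z)|_{\fu^-}\|,\ \|\Ad(z^{-1})|_{\fu^+}\|\big)>0.\]
This function is submultiplicative. If $\theta(z)\in\cC\times V^L$, then $s(z^n)\to0$. Conversely, $s(z)<1$ implies $\theta(z)\in\cC\times V^L$. For $h\in\cB$ and $\eps>0$ we set
\[s(h):=s(z(h)),\qquad \sigma(h):=\max(|u^-(h)|,|u^+(h)|)+s(h),\qquad H_\eps:=\{h\in\cB\mid\sigma(h)\le\eps\}.\]

\begin{lemma}\label{lem:semigroup}
There is $\eps_0>0$ such that, for $\eps\le\eps_0$, the set $H_\eps$ is a semigroup. For $h,h'\in H_\eps$ we have $s(hh')\le\frac12\min(s(h),s(h'))$ and $z(hh')=z(h)\,c\,z(h')$, where $c\in Z$ is within $O(\eps)$ of the identity.
\end{lemma}
\begin{proof}
In \eqref{eq:product}, the elements $v^\pm$ and $c$ are within $O(\eps)$ of the identity. So $s(c)\le2$, and $s(hh')\le2s(h)s(h')\le2\eps\min(s(h),s(h'))$. Near the identity of $U^-$ we have $|uu'|\le|u|+2|u'|$. Therefore
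\[|u^-(hh')|+s(hh')\le|u^-(h)|+O(\eps)s(h)\le\sigma(h)\]
for small $\eps$. Symmetrically, $|u^+(hh')|+s(hh')\le\sigma(h')$.
\end{proof}

\begin{lemma}\label{lem:sandwich}
Fix $k,k'\in\cB$. If $\sigma(h)$ is small enough, then $khk'\in\cB$ and $z(khk')=c\,z(h)\,c'$. As $\sigma(h)\to0$, we have
\[u^-(khk')\to u^-(k),\qquad c\to z(k),\qquad c'\to z(k'),\qquad u^+(khk')\to u^+(k').\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:product} to $(h,k')$. Here $v^-\to u^-(k')$, while the other two factors tend to $1$. So $u^-(hk')\to1$, $u^+(hk')\to u^+(k')$, and $z(hk')=z(h)c'$ with $c'\to z(k')$. In particular $s(hk')\to0$. Now apply \eqref{eq:product} to $(k,hk')$ in the same way.
\end{proof}

\begin{lemma}\label{lem:straighten}
Let $k_n\to k\in\cB$, and let $z_n\in Z$ satisfy $s(z_n)\to0$. For large $n$ we have $k_nz_n=p_n(c_nz_n)p_n^{-1}$, where $p_n\to u^-(k)$, $c_n\in Z$ and $c_n\to z(k)$.
\end{lemma}
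\begin{proof}
The maps $x\mapsto u^-(k_nz_nxz_n^{-1})$ converge to the constant $u^-(k)$, uniformly on compact subsets of $U^-$. By Brouwer's theorem they have fixed points $x_n\to u^-(k)$. So $k_nz_nx_nz_n^{-1}=x_nc_nv_n$, with $c_n\to z(k)$ in $Z$ and $v_n\to u^+(k)$ in $U^+$. This reads
\[x_n^{-1}k_nz_nx_n=z_n'v_n',\qquad\text{where } z_n':=c_nz_n\text{ and } v_n':=z_n^{-1}v_nz_n\to1.\]
For the same reason, the maps $y\mapsto z_n'^{-1}yz_n'v_n'$ of $U^+$ have fixed points $y_n\to1$. Then $z_n'v_n'=y_n^{-1}z_n'y_n$, and we take $p_n=x_ny_n^{-1}$.
\end{proof}

\section{The cone of invariants}\label{sec:cone}

Let $\Gamma$ be a Zariski-dense subgroup of $H$. Let $\cK\subset\fa\times V^L$ be the closure of the union of the rays $\R_{>0}\Theta(g)$, for generic $g\in\Gamma$. This section is devoted to the following result.

\begin{proposition}\label{prop:cone}
The group $\Gamma$ contains generic elements. The cone $\cK$ is convex and invariant under $-w_0$. If $V^G=0$, its linear span contains $\fa_S\times V^L$.
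\end{proposition}

Invariance follows from the formula for $\Theta(g^{-1})$. In Subsections \ref{ssec:convex} and \ref{ssec:span} we assume that generic elements exist. Subsection~\ref{ssec:exist} removes this assumption.

\subsection{Convexity}\label{ssec:convex}

The two elements in the next lemma may belong to different sectors.

\begin{lemma}\label{lem:additive}
Let $g,h\in\Gamma$ be generic. After replacing $h$ by a conjugate in $\Gamma$, the product $g^nh^n$ is loxodromic for large $n$, and $\Theta(g^nh^n)=n\Theta(g)+n\Theta(h)+o(n)$.
\end{lemma}
\begin{proof}
Write $g=pz_1p^{-1}$ and $h=qz_2q^{-1}$, with $z_i\in Z$, $\theta(z_1)=\Theta(g)$ and $\theta(z_2)=\Theta(h)$. By Zariski density, we may conjugate $h$ in $\Gamma$ so that $k_1:=p^{-1}q$ and $k_2:=q^{-1}p$ lie in $\cB$. Then $g^nh^n$ is conjugate to $y_1y_2$, where $y_i:=z_i^nk_i$. We denote linear parts by a bar.

We first use the lemmas of Section~\ref{sec:prelim} for the zero representation, whose only sector is $\fa^{++}$. By Lemma~\ref{lem:sandwich}, we have $\bar k_1\bar z_2^n\bar k_2=u_n^-l_nu_n^+$, where $u_n^\pm$ converges in $N^\pm$ and $l_n\in M\exp(n\Jd(h)+O(1))$. Hence
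\[u_n^+\,\bar y_1\bar y_2\,(u_n^+)^{-1}=\big(u_n^+\cdot\bar z_1^nu_n^-\bar z_1^{-n}\big)\,\bar z_1^nl_n,\]
and the bracket converges to an element of $N^+$. Lemma~\ref{lem:straighten} gives $\varphi_1=\varphi_1(n)\in G$, converging to an element of $N^+$, such that
\[\varphi_1^{-1}\bar y_1\bar y_2\varphi_1\in M\exp\big(n\Jd(g)+n\Jd(h)+O(1)\big).\]
This proves the claim on Jordan projections.

Let $\varphi_2$ be defined likewise for $\bar y_2\bar y_1$. By \eqref{eq:conj}, both $\varphi_1^{-1}\bar y_1\varphi_2$ and $\varphi_2^{-1}\bar y_2\varphi_1$ lie in $L$. Since $\theta$ is a homomorphism on $L\ltimes V$, we get
\[\Mg(y_1y_2)=\pi(\varphi_1^{-1}y_1(0))+\pi(\varphi_2^{-1}y_2(0)).\]
Now $y_1(0)=z_1^n(0)+\bar y_1x$, where $x=\bar k_1^{-1}k_1(0)$ does not depend on $n$.
\begin{itemize}
\item By $L$-invariance of $\pi$, we have $\pi(\varphi_1^{-1}\bar y_1x)=\pi(\varphi_2^{-1}x)=O(1)$.
\item The vector $z_1^n(0)$ lies in $V^0$ and has norm $O(n)$. For $u\in N^+$ and $v\in V^0$ we have $\pi(uv)=\pi(v)$. So $\pi(\varphi_1^{-1}z_1^n(0))=n\Mg(g)+o(n)$.
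\end{itemize}
The term $\pi(\varphi_2^{-1}y_2(0))$ is treated in the same way.
\end{proof}

Apply the lemma to $g^a$ and $h^b$, for positive integers $a,b$. The vector $a\Jd(g)+b\Jd(h)$ is generic for all but finitely many ratios $a/b$. For the other ratios we get $a\Theta(g)+b\Theta(h)\in\cK$. As $\cK$ is closed, it is convex.

\subsection{Absence of linear relations}\label{ssec:span}

A linear relation between the two invariants equates a rational function with a sum of logarithms. Zariski density does not apply directly to such an equation, and we use the following lemma instead.

\begin{lemma}\label{lem:germ}
Let $B\in\GL_d(\R)$ have all its eigenvalues of modulus less than $1$, and let $\Lambda\subset\R^d$ be Zariski-dense. Let $f$ be real-analytic near $0$. Suppose that, for each $x\in\Lambda$, we have $f(B^nx)=0$ for all large $n$. Then $f$ vanishes near $0$.
\end{lemma}
\begin{proof}
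Write $B=B_hB_0$ with commuting factors, where $B_h$ is diagonalizable with eigenvalues in $(0,1)$ and the eigenvalues of $B_0$ have modulus $1$. In coordinates that diagonalize $B_h$, each monomial $Q$ satisfies $Q\circ B_h=rQ$ for some $r\in(0,1]$. Only finitely many monomials have $r$ above a given positive number.

Suppose that the Taylor series of $f$ is nonzero. Let $r$ be the largest value that occurs in it, and $P\neq0$ the sum of the corresponding terms. The powers of $B_0$ grow at most polynomially, so Taylor's formula at a high enough order gives
\[f(B^nx)=r^nP(B_0^nx)+o(r^n).\]
For $x\in\Lambda$ we deduce that $P(B_0^nx)\to0$. This sequence is a linear combination of sequences $n^j\zeta^n$ with $|\zeta|=1$, so it vanishes identically. At $n=0$ we get $P(x)=0$. This contradicts the density of $\Lambda$.
\end{proof}

Assume that $V^G=0$, and let $\beta$ be a linear form on $\fa\times V^L$ that vanishes on $\cK$. We must show that it vanishes on $\fa_S\times V^L$. Conjugating $\Gamma$, we may assume that it contains a generic $g\in Z$ with $\theta(g)=\Theta(g)$. We use the sector of $\Jd(g)$, and the analytic function
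\[F:=\beta\circ\theta\circ z\colon\cB\to\R.\]
It satisfies $F(u^-hzu^+)=F(h)+\beta\theta(z)$ for $h\in\cB$, $u^\pm\in U^\pm$ and $z\in Z$.
\begin{itemize}
\item \emph{$F$ vanishes on $\Gamma\cap\cB$.} Let $k\in\Gamma\cap\cB$. By Lemma~\ref{lem:straighten}, for large $n$ the element $kg^n$ is generic, and $\Theta(kg^n)=\theta(c_n)+n\Theta(g)$ with $c_n\to z(k)$. So $\beta\theta(c_n)=0$, and $F(k)=0$.

\item \emph{For $k\in\Gamma\cap\cB$, we have $F(kx)=0$ for all $x\in U^-$ near $1$.} Let $k'\in\Gamma\cap\cB$ and $x=u^-(k')$. Then
\[kg^nk'=k(g^nxg^{-n})\cdot g^nz(k')\cdot u^+(k').\]
By the first point, $F(kg^nxg^{-n})=0$ for large $n$. The elements $u^-(k')$ are Zariski-dense in $U^-$. So Lemma~\ref{lem:germ} applies, in exponential coordinates, with $B=\Ad(g)|_{\fu^-}$.

\item \emph{For $Y\in\fu^-$, seen as a left-invariant vector field, $YF=0$ on $\cB$.} The differential of $\beta\theta$ is a left-invariant one-form on $Z$, and $z$ is a regular map. So $YF$ is a regular function on $\cB$. It vanishes on $\Gamma\cap\cB$ by the second point, hence everywhere.
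\end{itemize}
By definition we also have $YF=0$ for $Y\in\fu^+$. Thus the differential $dF_1$ vanishes on $\fu^+$, on $\fu^-$ and on $[\fu^+,\fu^-]$. It vanishes on $[\mathfrak z,\mathfrak z]$, as $F|_Z$ is a homomorphism. So it vanishes on $[\fh,\fh]$. Since $V^G=0$, this ideal contains $\fa_S$ and $V$. But $dF_1$ coincides with $\beta$ on $\fa\times V^L$, which concludes the proof.

\subsection{Existence of generic elements}\label{ssec:exist}

A Zariski-dense subgroup of a semisimple real group contains loxodromic elements \cite{BL93,Pra94}. Hence so does $\ell(\Gamma)$. For the zero representation, generic just means loxodromic, so the two previous subsections apply to $\ell(\Gamma)$. The closed cone $\mathcal L$ generated by the Jordan projections of its loxodromic elements is therefore convex, and its span contains $\fa_S$.

Suppose that a nonzero restricted weight $\lambda$ of $\rho$ vanishes on $\mathcal L$. Then it vanishes on $\fa_S$, so it defines a homomorphism $G\to\R$. Let $g\in\ell(\Gamma)$ be loxodromic. By Lemma~\ref{lem:straighten}, for all $k$ in a nonempty Zariski-open subset of $\ell(\Gamma)$, the element $kg^n$ is loxodromic for large $n$. So $\lambda(k)=0$ for these $k$. But a power of $e^\lambda$ is a nonconstant regular function on $G$, namely the determinant on the $\lambda$-weight space of $\ft$ in $V$. This contradicts Zariski density.

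Being convex, $\mathcal L$ is thus not covered by the kernels of the nonzero restricted weights. Genericity is an open condition, so $\Gamma$ has a generic element. This proves Proposition~\ref{prop:cone}.

\section{A criterion for non-properness}\label{sec:nonproper}

If $D\in\GL(V)$ commutes with $\rho(G)$, we write $\hat D$ for the automorphism $\tau_vg\mapsto\tau_{Dv}g$ of $H$. The goal of this section is the following result. Only the case $D=\Id$ is needed for semisimple groups.

\begin{proposition}\label{prop:nonproper}
Assume that $S$ is not compact and that $V^G=0$. Let $\Gamma$ be a Zariski-dense subgroup of $H$. Suppose that some $D\in\GL(V)$ commuting with $\rho(G)$ has these properties:
\begin{enumerate}[label=\textnormal{(H\arabic*)}]
\item $\hat D(\Gamma)$ is conjugate to $\Gamma$ in $H$;
\item $D$ has no eigenvalue in $(0,1]$ on the space $\{v\in V^L\mid w_0v=-v\}$.
\end{enumerate}
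Then $\Gamma$ does not act properly on $V$.
\end{proposition}

We decompose $V^0=E\oplus E'\oplus V^a$. Here $V^a$ is the orthogonal complement of $V^L$ in $V^0$. The spaces $E$ and $E'$ are the $D$-invariant summands of $V^L$ on which the eigenvalues have modulus $\le1$ and $>1$ respectively. We change the Euclidean structure on $V^L$ so that $E\perp E'$, and call $\pi_E$ the orthogonal projection onto $E$.

\subsection{Choice of a sector}

\begin{lemma}\label{lem:sector}
There is a sector $\cC$ such that the positive multiples of the vectors $\pi_E\Mg(g)$, for loxodromic $g\in\Gamma$ with $\Jd(g)\in\cC$, form a nonempty dense subset of $E$.
\end{lemma}
\begin{proof}
Let $\cK'$ and $\cK_E$ be the projections of $\cK$ to $\fa\times E$ and to $E$. By Proposition~\ref{prop:cone}, $\cK_E$ is a convex cone that spans $E$ and is invariant under $-w_0$. It is invariant under $D$ by (H1), since $\Theta(\hat Dg)=(\Jd(g),D\Mg(g))$.

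We claim that $\cK_E=E$. Otherwise its dual cone is nonzero. This dual cone is closed, contains no line, and is invariant under $-w_0$ and $D$. For any nonzero element $\phi$ of it, $\phi-w_0\phi$ is another nonzero element. So its intersection with $\ker(w_0+\Id)$ is again a nonzero, closed, $D$-invariant convex cone without lines. By Brouwer's theorem, it contains an eigenvector of $D$ with a positive eigenvalue. This eigenvalue is at most $1$ by definition of $E$, which contradicts (H2).

It follows that the relative interior of $\cK'$ projects onto $E$, so it contains a point $(X,0)$. By Proposition~\ref{prop:cone}, the span of $\cK'$ has the form $\fa'\times E$, where the subspace $\fa'$ contains generic vectors. Perturbing $X$ in $\fa'$, we may assume that $X$ is generic. Let $\cC$ be its sector. For all small $v\in E$ we have $(X,v)\in\cK'$, and the lemma follows from the definition of $\cK$.
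\end{proof}

We fix this sector. Conjugating $\Gamma$, we assume that it contains some $g\in Z$ with $\theta(g)\in\cC\times V^L$. We set $\Gamma_\eps:=\Gamma\cap H_\eps$, always with $\eps\le\eps_0$.

An element $z\in Z$ acts on $V^0$ as an isometry $y\mapsto r(z)y+m(z)$, where $r(z)$ lies in the image of $M$. The map $\pi\circ m$ is a homomorphism on $Z$. For $h\in\cB$ we write $r(h):=r(z(h))$ and $m(h):=m(z(h))$.

Each $f\in\Gamma_\eps$ sends the point $u^+(f)^{-1}(0)$ to the point $u^-(f)(m(f))$. So Proposition~\ref{prop:nonproper} follows once we find, for one $\eps$,
\begin{equation}\label{eq:goal}
\text{a sequence $f_j\in\Gamma_\eps$ such that $s(f_j)\to0$ and $m(f_j)$ is bounded.}
\end{equation}

\subsection{Operations on words}

The first lemma brings a product back into the semigroup.

\begin{lemma}\label{lem:return}
Let $k,k'\in\cB$. There is $\eps_1>0$ with the following property. For every $\eps>0$ and every large enough $N$, there is a compact set $Q\subset Z$ such that, for all $h\in H_{\eps_1}$, the element $h^*:=g^Nkhk'g^N$ satisfies
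\[h^*\in H_\eps,\qquad z(h^*)\in Q\,z(h)\,Q,\qquad s(h^*)\le\eps s(h).\]
\end{lemma}
\begin{proof}
Let $x=khk'$. By Lemma~\ref{lem:sandwich}, if $\eps_1$ is small, then $u^\pm(x)$ are bounded and $z(x)=cz(h)c'$ with $c,c'$ bounded. We have $u^-(h^*)=g^Nu^-(x)g^{-N}$, $z(h^*)=g^Nz(x)g^N$ and $u^+(h^*)=g^{-N}u^+(x)g^N$. It remains to recall that $s(g^N)\to0$.
\end{proof}

The second lemma corrects the $E$-component at a bounded cost.

\begin{lemma}\label{lem:correct}
For every $\eps$ there is $C_0$ with the following property. For every $C_1$ there is $C_2$ such that, whenever $f\in\Gamma_\eps$ and $\|\pi_Em(f)\|\le C_1$, some $f^\sharp\in\Gamma_\eps$ satisfies
\[\|\pi_Em(f^\sharp)\|\le C_0,\qquad\|m(f^\sharp)-m(f)\|\le C_2,\qquad s(f^\sharp)\le s(f).\]
\end{lemma}
\begin{proof}
We may assume $E\neq0$. By Lemma~\ref{lem:sector} and compactness, there are $\kappa>0$ and finitely many $g_i\in\Gamma$ with $\Jd(g_i)\in\cC$, such that each unit vector $e\in E$ satisfies $\langle\pi_E\Mg(g_i),e\rangle\le-\kappa$ for some $i$. Write $g_i=p_iz_ip_i^{-1}$ with $z_i\in Z$ and $\theta(z_i)=\Theta(g_i)$. Conjugating $g_i$ in $\Gamma$, we may assume that $p_i^{\pm1}\in\cB$.

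Apply Lemma~\ref{lem:return} with $k=p_i$, $k'=p_i^{-1}$ and $h=z_i^n$. We obtain $N$ such that, for all large $n$, the elements $h_i:=g^Ng_i^ng^N$ lie in $\Gamma_\eps$, and $\pi m(h_i)=n\Mg(g_i)+O(1)$. By Lemma~\ref{lem:semigroup},
\[\Delta_i(f):=\pi_Em(fh_i)-\pi_Em(f)=n\,\pi_E\Mg(g_i)+O(1),\]
uniformly in $n$ and in $f\in\Gamma_\eps$. Fix $n$ so large that, for each $f$ and each unit vector $e\in E$, we have $\langle\Delta_i(f),e\rangle\le-1$ for some $i$. By Lemma~\ref{lem:semigroup} again, there is $C\geq1$ with $\|m(fh_i)-m(f)\|\le C$ for all $f$ and $i$.

Set $C_0:=C^2$ and $y:=\pi_Em(f)$. If $\|y\|>C_0$, then for a suitable $i$,
\[\|y+\Delta_i(f)\|^2\le\|y\|^2-2\|y\|+C^2\le\|y\|^2-1.\]
So at most $C_1^2$ right multiplications by elements $h_i$ bring $y$ into the ball of radius $C_0$. None of them increases $s$.
\end{proof}

The third lemma shrinks the $V^a$-component. We use the theorem of Seymour and Zaslavsky \cite{SZ84}: on a path-connected space with a finite measure of full support, the mean of a continuous integrable map to $\R^d$ equals its mean over some finite set.

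\begin{lemma}\label{lem:average}
There is an integer $p\geq1$ with the following property. For every $\eta>0$ and every small enough $\eps$, there is $C$ such that, for each $f\in\Gamma_\eps$, some $f'\in\Gamma_\eps$ satisfies $s(f')\le\frac12s(f)$ and
\[m(f')=p\,\pi m(f)+e,\qquad\text{with}\quad\|e\|\le\eta\|m(f)\|+C\quad\text{and}\quad\|\pi e\|\le C.\]
\end{lemma}
\begin{proof}
Let $R:=\bigcap_\eps\overline{r(\Gamma_\eps)}$, a nonempty compact set of orthogonal maps of $V^0$. By Lemma~\ref{lem:semigroup} it is a semigroup, hence a compact Lie group.

Let $k\in\Gamma\cap\cB$. Then $\sigma(g^Nkg^N)\to0$, and $r(g)^N\to\Id$ along a subsequence. So $r(k)\in R$. Since $r$ is regular on $\cB$, a vector fixed by $R$ is fixed by $r(\cB)$, hence by $L$. Therefore the Haar mean of $R$ is $\pi|_{V^0}$. Apply the Seymour--Zaslavsky theorem to the identity component of $R$, and translate the resulting set into each component. We obtain $r_1,\dots,r_p\in R$ with
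\[r_1+\dots+r_p=p\,\pi|_{V^0}.\]

Let $\eta'>0$. For small $\eps$, the set $r(\Gamma_\eps)$ lies within $\eta'$ of $R$, and the elements $c$ of Lemma~\ref{lem:semigroup} satisfy $\|r(c)-\Id\|\le\eta'$. Choose a finite set $\Phi\subset\Gamma_\eps$ such that each element of $R$ lies within $\eta'$ of $r(\Phi)$.

Given $f\in\Gamma_\eps$, choose $r_f\in R$ within $\eta'$ of $r(f)$. Choose $k_1,\dots,k_p\in\Phi$ with $r(k_1)$ within $\eta'$ of $r_1$, and $r(k_i)$ within $\eta'$ of $r_f^{-1}r_{i-1}^{-1}r_i$ for $i\ge2$. Set
\[f':=k_1fk_2f\cdots k_pf.\]
By Lemma~\ref{lem:semigroup}, $s(f')\le\frac12s(f)$, and $z(f')$ is the product of $z(k_1),z(f),\dots,z(k_p),z(f)$ with elements $c$ in between. The product of the factors that precede the $i$-th copy of $z(f)$ has rotation part $r_i'$, with $\|r_i'-r_i\|\le4p\eta'$. All factors other than $z(f)$ have bounded translation part. So
\[m(f')=\sum_ir_i'\,m(f)+O(1),\]
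uniformly in $f$. Take $\eta'=\eta/(4p^2)$. This gives the bound on $e$, and the bound on $\pi e$ holds because $\pi r_i'=\pi$.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Proposition~\ref{prop:nonproper}]
We choose the constants in the following order.
\begin{itemize}
\item Take $p$ from Lemma~\ref{lem:average}. Take $q\geq0$ with $p\|D^{-q}|_{E'}\|\le\frac14$, and $\eta>0$ with $\eta\|D^{-q}\|\le\frac14$.
\item By (H1), there is $k\in H$ with $k\hat D^{-q}(\Gamma)k^{-1}=\Gamma$. Multiplying $k$ on the left by an element of $\Gamma$, we may assume that $k^{\pm1}\in\cB$. Let $\eps_1$ be given by Lemma~\ref{lem:return} for $(k,k^{-1})$.
\item The automorphism $\hat D^{-q}$ preserves $U^\pm$ and $Z$. It multiplies $\sigma$ and $s$ by at most a constant $\kappa$, and $m(\hat D^{-q}h)=D^{-q}m(h)$. Take $\eps$ so small that $\kappa\eps\le\min(\eps_1,1)$ and that Lemma~\ref{lem:average} applies.
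\item Take $N$ from Lemma~\ref{lem:return} and $C_0$ from Lemma~\ref{lem:correct}.
\end{itemize}
Let $\Gamma'$ be the set of $f\in\Gamma_\eps$ with $\|\pi_Em(f)\|\le C_0$. It is nonempty by Lemma~\ref{lem:correct}. Let $x(f)$ be the norm of the component of $m(f)$ in $E'\oplus V^a$. The error terms below are uniform in $f\in\Gamma'$.

Given $f\in\Gamma'$, take $f'$ and $e$ from Lemma~\ref{lem:average}, and set
\[f'':=g^Nk\,\hat D^{-q}(f')\,k^{-1}g^N.\]
By Lemma~\ref{lem:return}, we have $f''\in\Gamma_\eps$ and $s(f'')\le s(f')\le\frac12s(f)$. Moreover, for some $r$ in the image of $M$,
\[m(f'')=rD^{-q}m(f')+O(1)=pD^{-q}\pi m(f)+rD^{-q}e+O(1).\]
Since $\pi_Em(f)$ and $\pi e$ are bounded, so is $\pi_Em(f'')$. By the choice of $q$ and $\eta$, we have $x(f'')\le\frac14x(f)+\frac14x(f)+O(1)$. Now apply Lemma~\ref{lem:correct} to $f''$. We obtain $f^\sharp\in\Gamma'$ with
\[x(f^\sharp)\le\tfrac12x(f)+O(1),\qquad s(f^\sharp)\le\tfrac12s(f).\]
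Iterating the map $f\mapsto f^\sharp$ gives a sequence as in \eqref{eq:goal}.
\end{proof}

\section{Construction of the group}\label{sec:construction}

In this section we prove that (c) implies (a). Condition (c) gives $V^-\neq0$, so $S$ is not compact. We treat the two cases together.
\begin{itemize}
\item In case (i), the index $i$ takes only the value $1$. We set $\chi_1=0$ and $v_0=0$.
\item In case (ii), $i\in\{1,2\}$, and $v_0$ is a nonzero vector of $V^G$.
\end{itemize}
Almost every $d\in T$ generates a Zariski-dense subgroup of $T$, since there are only countably many algebraic characters. We fix such a $d$, with $\chi_1(d)>0>\chi_2(d)$ in case (ii).

\subsection{Neutral forms}

Choose $v^i\in V^-$ of weight $\chi_i$, and let $\phi^i:=\langle v^i,\cdot\rangle$. We normalize so that $\phi^i(v^i)=2$. Both $v^i$ and $\phi^i$ are fixed by $L\cap S$ and reversed by $\tilde w_0$.

A transverse pair of flags in $G/P^+$ has the form $(\xi,\eta)=(\varphi P^+,\varphi\tilde w_0P^+)$, with $\varphi\in S$ unique modulo $L\cap S$. So
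\[v^i_{\xi,\eta}:=\varphi v^i\qquad\text{and}\qquad\nu^i_{\xi,\eta}:=\phi^i\circ\varphi^{-1}\]
are well defined and continuous. For $\gamma\in G$, $x\in V$ and any flag $\eta'$ transverse to $\xi$, we have
\begin{equation}\label{eq:neutral}
v^i_{\eta,\xi}=-v^i_{\xi,\eta},\qquad\nu^i_{\gamma\xi,\gamma\eta}(\gamma x)=e^{\chi_i(\gamma)}\nu^i_{\xi,\eta}(x),\qquad\nu^i_{\xi,\eta'}(v^i_{\xi,\eta})=2.
\end{equation}
For the last identity, passing from $\eta$ to $\eta'$ replaces $\varphi$ by $\varphi u$ with $u\in N^+$. The vector $u^{-1}v^i-v^i$ lies in higher weight spaces, so $\phi^i$ kills it. Note also that $\nu^i_{\xi,\eta}$ kills every weight space of $\ft$ other than that of $\chi_i$.

\subsection{The generators}\label{ssec:generators}

For loxodromic $b\in S$, let $b^+$ be its attracting flag and $b^-:=(b^{-1})^+$. The vector $v^i_b:=v^i_{b^+,b^-}$ is fixed by $b$, and $v^i_{b^{-1}}=-v^i_b$.

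By Lemma~4.3 of \cite{Ben97}, there are loxodromic $a_1,a_2\in S$ such that the four flags $a_1^\pm,a_2^\pm$ are pairwise transverse, each $a_j$ generates a Zariski-connected group, and together they generate a Zariski-dense subgroup of $S$. These properties persist when $a_1,a_2$ are replaced by positive powers. We call $a_1^{\pm1},a_2^{\pm1}$ the \emph{letters}.

By \eqref{eq:neutral} and continuity, the flags $b^+$ have compact neighborhoods $O_b$ such that, for distinct letters $b,b'$ and all $(\xi,\eta)\in O_b\times O_{b'}$,
\begin{equation}\label{eq:positive}
\text{$\xi$ and $\eta$ are transverse,}\qquad\text{and}\qquad\nu^i_{\xi,\eta}(v^i_b)\ge1.
\end{equation}
Passing to powers, we may assume that $bO_{b'}\subset O_b$ whenever $b'\neq b^{-1}$. Define
\[g_{a_1}(x):=da_1x+v_0+\sum_iv^i_{a_1},\qquad g_{a_2}(x):=a_2x+\sum_iv^i_{a_2},\qquad g_{a_j^{-1}}:=g_{a_j}^{-1}.\]
For every letter $b$, the component of $g_b(0)$ of $\ft$-weight $\chi_i$ is $v^i_b$, or $e^{-\chi_i(d)}v^i_b$ if $b=a_1^{-1}$. So there is $c>0$ such that $\nu^i_{\xi,\eta}(g_b(0))\ge c$ for all $(\xi,\eta)$ as in \eqref{eq:positive}.

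Let $\Gamma$ be generated by the $g_b$. Its linear part has the same commutator subgroup as $\langle a_1,a_2\rangle$. So the Zariski closure of this linear part contains $S$, hence $d$, hence $G$.

\subsection{Properness}

Let $\gamma=g_{b_1}\cdots g_{b_n}$ be a reduced word, and suppose that $x$ and $\gamma x$ lie in a bounded set $B$. We will bound $n$ in terms of $B$. This shows that $\Gamma$ is free and acts properly.

Extend the word to a reduced word $b_0b_1\cdots b_{n+1}$. For $1\le j\le n+1$, put
\[\xi_j:=b_j\cdots b_n\,b_{n+1}^+,\qquad\eta_j:=b_{j-1}^{-1}\cdots b_1^{-1}\,b_0^-,\qquad x_j:=g_{b_j}\cdots g_{b_n}(x).\]
Then $(\xi_j,\eta_j)\in O_{b_j}\times O_{b_{j-1}^{-1}}$. So the forms $\nu^i_j:=\nu^i_{\xi_j,\eta_j}$ are uniformly bounded. For $j\le n$ we have $(\xi_j,\eta_j)=b_j(\xi_{j+1},\eta_{j+1})$, and \eqref{eq:neutral} gives
\[\nu^i_j(x_j)=e^{\chi_i(\ell(g_{b_j}))}\nu^i_{j+1}(x_{j+1})+\nu^i_j(g_{b_j}(0))\ge e^{\chi_i(\ell(g_{b_j}))}\nu^i_{j+1}(x_{j+1})+c.\]
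Let $n_j$ be the exponent sum of $a_1$ in $b_1\cdots b_j$. By induction,
\begin{equation}\label{eq:growth}
\nu^i_1(\gamma x)-e^{n_n\chi_i(d)}\nu^i_{n+1}(x)\ \ge\ c\sum_{j=0}^{n-1}e^{n_j\chi_i(d)}.
\end{equation}
\begin{itemize}
\item In case (i), the left side is bounded and the right side equals $cn$.
\item In case (ii), the $G$-equivariant projection of $\gamma x-x$ to $V^G$ is $n_nv_0$. So $n_n$ is bounded, and so is the left side of \eqref{eq:growth}. For each $j$, one of the numbers $e^{n_j\chi_1(d)}$ and $e^{n_j\chi_2(d)}$ is at least $1$. Adding the two inequalities \eqref{eq:growth} therefore bounds $cn$.
\end{itemize}
This proves that (c) implies (a).

\section{Proof of the Main Theorem}\label{sec:proof}

Clearly (a) implies (b), so it remains to deduce (c) from (b). Let $\Gamma\subset G\ltimes V$ act properly and have Zariski-dense linear part. We will use the fact that the commutator subgroup of a Zariski-dense subgroup is Zariski-dense in the commutator subgroup.

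\paragraph{Reduction to a Zariski-dense group.}
The translations in the Zariski closure of $\Gamma$ form a $G$-invariant subspace $V'$. A Levi subgroup of this closure maps isomorphically onto the Zariski closure of $G$. It fixes a point of $V$, by complete reducibility. Taking this point as the origin, we find that $\Gamma$ is a Zariski-dense subgroup of $G\ltimes V'$. It acts properly on $V'$, and condition (c) for $V'$ implies condition (c) for $V$. So we assume that $V'=V$.

\paragraph{The group $S$ is not compact.}
Otherwise $[\Gamma,\Gamma]$ acts properly by Euclidean isometries. By Bieberbach's theorem, it then has a finite index subgroup whose commutator subgroup is finite. But the linear part of that commutator subgroup is Zariski-dense in $S\neq\{1\}$, a contradiction.

\paragraph{The case $V^G=0$.}
If (i) failed, Proposition~\ref{prop:nonproper} would apply with $D=\Id$. So (i) holds.

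\paragraph{The case $V^G\neq0$.}
Suppose that (c) fails. Two nonzero linear forms either are positive multiples of each other or take opposite signs somewhere. So $\Omega^-$ is empty or lies in an open half-line of $\ft^*$.

Write $V=V^S\oplus V_1$, where $V_1$ is the sum of the nontrivial irreducible $S$-submodules. The second derived subgroup $\Gamma_1$ of $\Gamma$ is a Zariski-dense subgroup of $S\ltimes V_1$, and it acts properly on $V_1$. We will contradict this by applying Proposition~\ref{prop:nonproper} to $S$, $V_1$ and $\Gamma_1$.

Let $t\in\Gamma$, and write $\ell(t)=ds$ with $d\in T$ and $s\in S$. Put $D:=\rho(d)|_{V_1}$. Translations along $V^S$ centralize $S\ltimes V_1$. So conjugation by $t$ acts on $S\ltimes V_1$ as $\hat D$ composed with an inner automorphism. As $t$ normalizes $\Gamma_1$, (H1) holds. It remains to choose $t$ so that (H2) holds. (If $G$ is semisimple, we may take $t=1$.)

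Let $J$ be the space of vectors of $V$ that are fixed by $L\cap S$ and reversed by $\tilde w_0$. It is $T$-invariant, and $V^-=J^{T_c}$. Take $n\geq1$ such that, for every character $\vartheta$ of $T$ in $J\otimes\mathbb C$, the power $\vartheta^n$ extends to an algebraic character of $G$. There are two kinds of such characters.
\begin{itemize}
\item If $\vartheta$ is trivial on $T_c$, then $\vartheta=e^\chi$ with $\chi\in\Omega^-$. So $\vartheta^n\neq1$.
\item Otherwise $\vartheta^n$ is nontrivial on the connected compact group $T_c$. So $\vartheta^n\neq\bar\vartheta^n$.
\end{itemize}
By Zariski density, some $t\in\Gamma$ satisfies all these inequalities at $\ell(t)$. Replacing $t$ by $t^{-1}$ if necessary, we have $\chi(d)>0$ for all $\chi\in\Omega^-$. Then every eigenvalue of $d$ on $J$ is non-real or greater than $1$. This gives (H2), and the Main Theorem is proved. \qed

\section{A non-reductive example}\label{sec:nonred}

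We now prove Theorem~\ref{thm:nonred}, by deforming a Margulis group inside the semidirect product of $\SL_3(\R)$ and a Heisenberg group.

\subsection{The generators}

Let $\langle\cdot,\cdot\rangle$ now be the form of signature $(2,1)$ on $\R^3$. For $A\in\SL_3(\R)$, define $A^\dagger$ by $\langle Ax,A^\dagger y\rangle=\langle x,y\rangle$. For $u,w\in\R^3$, consider the affine map of $\R^3\oplus\R^3\oplus\R$ given by
\[[A,u,w]\colon(x,y,c)\mapsto\big(Ax+u,\ A^\dagger y+w,\ c+\langle Ax,w\rangle-\langle u,A^\dagger y\rangle\big).\]
Its inverse is $[A^{-1},-A^{-1}u,-(A^\dagger)^{-1}w]$. The linear parts of these maps form a group $G'\cong\SL_3(\R)\ltimes(\R^3\oplus(\R^3)^*)$. For its Levi factor, $V^L$ is the invariant line, so (c) fails.

Take $a_1,a_2$ and the vectors $v_b$ from Subsection~\ref{ssec:generators}, for $\SO^+(2,1)$ acting on $\R^3$. Our generators are maps $[A_j,u_j,w_j]$ close to $[a_j,v_{a_j},v_{a_j}]$, for $j=1,2$. We choose them so that $A_1,A_2$ generate a Zariski-dense subgroup of $\SL_3(\R)$, and so that the two generators have no common fixed point in the $x$-space or in the $y$-space. These conditions hold for a dense set of choices. The $\SL_3(\R)$-modules $\R^3$ and $(\R^3)^*$ are irreducible and not isomorphic. So the Levi subgroup argument of Section~\ref{sec:proof} shows that the linear part is Zariski-dense in $G'$.

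\subsection{Moving frames}

Along a bi-infinite reduced word, the Schottky group $\langle a_1,a_2\rangle$ carries an invariant splitting of $\R^3$. It consists of the two isotropic lines given by the ends of the word, and their orthogonal line. The letters preserve the oriented unit vectors of this middle line. After passing to powers of $a_1,a_2$, they expand one isotropic line and contract the other by factors of at least $4$. By \eqref{eq:positive}, after scaling all the $v_b$ by a constant, the middle coordinates of the translation parts are at least $2$.

This is a dominated splitting of a linear cocycle over a compact shift space. It persists, and varies continuously, under small perturbations of the letters \cite{HPS77}. So for any $\eps>0$, the following holds once our generators are close enough to the unperturbed ones.

Take a reduced word of length $n$, and let $(x_j,y_j,c_j)$, for $0\le j\le n$, be the successive images of a point under its letters. There are bases of $\R^3$, one for each $j$, in which the linear maps applied to $x$ are diagonal, with entries
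\[|\lambda_j|\ge2,\qquad|\alpha_j-1|\le\eps,\qquad|\mu_j|\le\tfrac12.\]
These bases and their dual bases are bounded, independently of the word and of $\eps$. We express $y_j$ in the dual bases. The middle coordinates $X_j,Y_j$ of $x_j,y_j$ then satisfy
\[X_{j+1}=\alpha_jX_j+\beta_j,\qquad Y_{j+1}=\alpha_j^{-1}Y_j+\beta_j',\qquad\text{with $\beta_j,\beta_j'\ge1$ and bounded.}\]

\subsection{Properness}

Suppose that all coordinates at times $0$ and $n$ are bounded by $R$. We must bound $n$ in terms of $R$.

Run the recursion forwards for the contracted coordinates and backwards for the expanded ones. This bounds each non-middle coordinate of $x_j$ and $y_j$ by $O(1)+2^{-\min(j,n-j)}R$. Hence
\begin{equation}\label{eq:center}
\Big|c_n-c_0-\sum_{j=0}^{n-1}\big(\alpha_j\beta_j'X_j-\alpha_j^{-1}\beta_jY_j\big)\Big|\le C(n+R),
\end{equation}
with $C$ independent of $\eps$ and $R$. Set $C':=2C+2$, and fix $\eps:=1/(2C')$.
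\begin{itemize}
\item Once $X_j$ or $Y_j$ is nonnegative, it stays so. The indices where both are nonnegative form a final segment, along which $X_jY_j$ increases by at least $1$ at each step. The indices where both are negative form an initial segment, along which $X_jY_j$ decreases by at least $1$ at each step. So each segment has at most $R^2+1$ elements, and contributes $O_R(1)$ to the sum in \eqref{eq:center}.
\item At all other indices exactly one of $X_j,Y_j$ is negative, and it is always the same one. So the corresponding terms of the sum all have the same sign, and have modulus at least $\frac12|X_j|$.
\item If $|X_j|\le C'$, then $X_{j+1}\ge X_j+\frac12$. If $X_j>C'$, then $X_{j+1}>C'$. So $|X_j|\le C'$ for at most $4C'+1$ indices.
\end{itemize}
The sum in \eqref{eq:center} therefore has modulus at least $(C+1)n-O_R(1)$. Since $|c_n-c_0|\le2R$, we get $n=O_R(1)$. The group is thus free and acts properly, which proves Theorem~\ref{thm:nonred}. \qed

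\end{document}
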